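\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amscd}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand\de{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hO}{\widehat{O}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\Coend}{\mathrm{CoEnd}}

\title{Self-dual operads and the Fulton--MacPherson operad}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In this note we prove a converse to the self-duality of the Fulton--MacPherson operad $F_n$. Salvatore \cite{Sal} showed that $F_n$ is isomorphic to its Boardman--Vogt resolution $WF_n$ \cite{BV}, so that the spaces $WF_n(k)$ satisfy Poincar\'e--Lefschetz duality. This is the geometric form of the Koszul self-duality of the little discs operad \cite{GJ,Fr1,CS,Mal}. Chen, Malin and Salvatore \cite{CMS} constructed infinitely many other operads of manifolds that are isomorphic to their resolutions.

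We show that an operation of arity zero removes this freedom. Among simply connected unital operads of finite type, the Koszul self-dual ones are those that model $n$-fold loop spaces for some $n$. Together with $E_\infty$, they are also exactly the coherent operads of Lurie \cite{Lur}. If in addition the operad is made of manifolds and its forgetful maps are bundles, then it is equivalent to $F_n$. The earlier recognition criteria for little discs operads assume part of the answer: the braid groups for $n=2$ \cite{Fie}, a cell structure modelled on configuration spaces \cite{Ber}, or, rationally, the homology operad \cite{FW}.

\medskip

We work with compactly generated spaces and index operads by finite sets. We write $O(k)=O(\{1,\dots,k\})$, and $S+a$ for the set $S$ with a new element $a$. An operad $O$ is {\em unital} if $O(\emptyset)$ and $O(1)$ are points. Composing with the point of $O(\emptyset)$ then gives {\em forgetful maps} $O(S+a)\to O(S)$. We regard $F_n$ as unital by forgetting points of a configuration.

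Our trees are rooted and have labelled leaves, and each vertex has at least two inputs. For a tree $T$ let $O(T)$ be the product of the values of $O$ on the sets of inputs of its vertices. A point of $WO(S)$ consists of a tree $T$ with leaves $S$, a point of $O(T)$, and a length in $[0,1]$ for each internal edge, where edges of length $0$ are contracted. The trees with an edge of length $1$ form the subspace $\de WO(S)$ of decomposable elements. The trees with one vertex form a deformation retract $O(S)\subset WO(S)$. Filtering by the number of internal edges gives a spectral sequence
\begin{equation}\label{ss}
E^1_{p,*}=\bigoplus_{T \text{ with } p \text{ internal edges}}H_*(O(T))\ \Longrightarrow\ H_*(WO(k),\de WO(k)).
\end{equation}
When the homology of $O$ is free, the first page is the bar complex of the operad $H_*(O)$. Up to a shift, the abutment is the homology of the bar construction of $O$, whose dual is the Koszul dual operad. We use the following properties of $F_n$.

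\begin{Fact}\label{fact}
Let $n\geq 3$.
\begin{itemize}
\item The Poisson operad $H_*(F_n;\Z)$ is free of rank $k!$ in arity $k$. It is generated in arity $2$, with relations in arity $3$. The ring $H^*(F_n(k);\Z)$ is generated by classes pulled back from $F_n(2)=S^{n-1}$ along forgetful maps \cite{Coh}.
\item The space $WF_n(k)$ is a compact orientable manifold with boundary $\de WF_n(k)$ \cite{Sal}.
\item Over $\Z$ and over any field, the bar complex of $H_*(F_n)$ in arity $k$ has homology only in the top column $p=k-2$ \cite{GJ,Fr1}. By \eqref{ss} and duality, this homology has rank $k!$.
\end{itemize}
\end{Fact}

Every unital operad is weakly equivalent to one whose forgetful maps are Hurewicz fibrations: take a Reedy fibrant replacement of its singular complex \cite[\S 8.4]{Fr2} and realize it \cite[\S 4.5]{FP}. We always assume that $O$ has this property. Put $L=O(2)$. For $y\in O(S)$ let $P_y$ be the fibre of $\pi:O(S+*)\to O(S)$ over $y$. Calling $*$ the second input of $u\in L$, we get maps
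$$\sigma_i,\sigma_\infty:L\to P_y,\qquad \sigma_i(u)=y\circ_i u\quad(i\in S),\qquad \sigma_\infty(u)=u\circ_1 y.$$
For $y'\in O(S')$, composition with $y'$ and with $y$ gives a commutative square
\begin{equation}\label{square}
\begin{CD}
L @>{\sigma_i}>> P_y\\
@V{\sigma_\infty}VV @VVV\\
P_{y'} @>>> P_{y\circ_i y'}.
\end{CD}
\end{equation}
The operad is {\em coherent} if all these squares, including those with $S'=\emptyset$, are homotopy pushouts. This is Lurie's condition for modules over an $O$-algebra to form a well behaved operadic category \cite[\S 3.3]{Lur}; see also \cite{Toe}.

The spaces $\Map_*(S^n,\bigvee_S S^n)$ form an operad $\Coend(S^n)$ that acts on $n$-fold loop spaces. Let $C$ be an operad such that $C(\emptyset)$ is a point and each $C(k)\to C(k)/\Sigma_k$ is a principal bundle. An operad map $C\to\Coend(S^n)$ gives a natural map $\alpha:CX\to\Omega^n\Sigma^nX$, where $CX$ is the free $C$-algebra on a based space $X$. We call $O$ an {\em $n$-fold loop space operad} if it is weakly equivalent to such a $C$, with $\alpha$ a weak equivalence for every connected CW complex $X$. By May's approximation theorem \cite{May} the little $n$-discs operad is one.

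\begin{Thm}\label{main}
Let $O$ be a unital operad whose spaces are simply connected and have finitely generated homology groups, with $O(2)$ not contractible. The following are equivalent.
\begin{itemize}
\item[(a)] Over every field and for every $k\geq2$, the vector spaces $H_*(O(k))$ and $H_*(WO(k),\de WO(k))$ have the same finite total dimension.
\item[(b)] For every $k\geq 2$, cap product with some homogeneous class is an isomorphism $H^*(WO(k);\Z)\cong H_*(WO(k),\de WO(k);\Z)$.
\item[(c)] $O$ is coherent.
\item[(d)] $H_*(O;\Z)$ is isomorphic to the operad $H_*(F_n;\Z)$ for some $n\geq3$.
\item[(e)] $O$ is an $n$-fold loop space operad for some $n\geq 3$.
\end{itemize}
The integer $n$ is determined by $O(2)\simeq S^{n-1}$.
\end{Thm}

Condition (a) is a very weak form of self-duality. It holds whenever the chains of $O$ over each field are equivalent, in any way, to a shift of their Koszul dual.

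We call a unital operad $O$ a {\em fibred manifold operad} of dimension $n$ if the following hold for $|S|\geq 2$.
\begin{itemize}
\item[(i)] $O(S)$ is a compact topological manifold of dimension $n(|S|-1)-1$ with a free action of $\Sigma_S$. Composition identifies its boundary with the colimit of the spaces $O(T)$, over the trees with leaves $S$ and at least one internal edge.
\item[(ii)] The map $\pi:O(S+*)\to O(S)$ is a fibre bundle whose fibre is a manifold.
\end{itemize}
Condition (i) defines the manifold operads of \cite{CMS} with free actions. It implies that each point is uniquely a composite of interior points along a tree, and that $O\cong WO$ in positive arities \cite{CMS}. The operad $F_n$ satisfies (i), and it satisfies (ii) by \cite[Ch.~5]{LV}.

\begin{Thm}\label{geom}
A fibred manifold operad of dimension $n\geq3$ with simply connected spaces is weakly equivalent to $F_n$, as an operad in positive arities.
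\end{Thm}

The picture behind both proofs is that for $F_n$ the fibre $P_y$ is an $n$-disc with one hole for each input, bounded by the spheres $\sigma_i$ and $\sigma_\infty$. We show that self-duality forces this picture up to homotopy. The forgetful maps produce so many cohomology classes that (a) leaves no room for others. Filling in the holes then gives a contractible space $D_y$. Maps $D^n\to D_y$ give the action on loop spaces, and homeomorphisms $D^n\to D_y$ give embedded little discs.

\medskip

Let $O$ be as in Theorem \ref{main}. Unless stated otherwise, coefficients are in a field. A {\em face} of $O(S)$ is a composition map $O(S/B)\times O(B)\to O(S)$, where $B\subset S$ and $2\leq|B|<|S|$. Up to homotopy each face factors through $\de WO(S)$. Let $p_{ab}:O(S)\to L$ forget all inputs except $a,b$ and rename these $1,2$. Then $p_{ba}=\tau p_{ab}$, where $\tau$ is the involution of $L$. For $v\in H^*(L)$ put $v_{ab}=p_{ab}^*v$. Observe that
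\begin{equation}\label{proj}
p_{i*}(y\circ_i u)=u,\qquad p_{j*}(y\circ_i u)=p_{ji}(y)\quad\text{for } j\neq i.
\end{equation}

\begin{Lem}\label{indep}
For $S\neq\emptyset$ consider the map
$$\mu:\ H^*(O(S))\ \oplus\ \bigoplus_{i\in S}H^*(O(S))\otimes\tH^*(L)\ \longrightarrow\ H^*(O(S+*))$$
given by $\pi^*$ on the first summand and by $x\otimes v\mapsto\pi^*x\cdot v_{i*}$ on the summand $i$. It is injective. If $|S|\geq2$, it remains injective after restriction to the faces.
\end{Lem}
\begin{proof}
Pull back along the map $O(S)\times L\to O(S+*)$ sending $(y,u)$ to $y\circ_iu$. By \eqref{proj}, the summand $i$ maps identically to $H^*(O(S))\otimes\tH^*(L)$. All the other summands land in $H^*(O(S))\otimes1$, the first one injectively. Now let $i$ vary.
\end{proof}

\begin{Lem}\label{three}
Suppose that every class in $H^*(O(3))$ agrees on the three faces with a class in the image of $\mu$. Then $\dim\tH^*(L)\leq1$. If $\tH^*(L)$ is spanned by a class $\omega\neq 0$ of degree $n-1$, then there is an injective map $\varphi:H_*(F_n)\to H_*(O)$ of operads in coalgebras.
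\end{Lem}
\begin{proof}
Let $v,w\in\tH^*(L)$ be nonzero and homogeneous. There are $\beta,\gamma\in H^*(L\times L)$ such that on the faces
$$v_{13}w_{23}=(p_{12},p_{13})^*\beta+(p_{12},p_{23})^*\gamma .$$
Parametrize the three faces by $(x,z)\in L\times L$, so that $(p_{12},p_{13},p_{23})$ is respectively $(x,z,\tau x)$, $(x,x,z)$ and $(x,z,z)$. Let $\beta',\gamma'$ be the components of $\beta,\gamma$ in $\tH^*(L)\otimes\tH^*(L)$. The three faces give
$$\beta'=(-1)^{|v||w|}\tau^*w\otimes v,\qquad \gamma'=v\otimes w,\qquad \beta'+\gamma'=0 .$$
Hence $w$ is a multiple of $v$. For $v=w=\omega$ we find $\tau^*\omega=(-1)^n\omega$, so we can identify $H_*(L)$ with $H_*(F_n(2))$ as coalgebras with involution.

Let $T$ be a binary tree with $k$ leaves. The composite of $L^{k-1}=O(T)\to O(k)$ with $p_{ab}$ is the projection to the vertex where $a$ and $b$ meet, possibly followed by $\tau$. So a monomial in the classes $\omega_{ab}$ has the same pullback to $O(T)$ as to $F_n(T)$. For $k=3$, the image of $H^*(O(3))$ in $\bigoplus_TH^*(O(T))$ is spanned by such monomials, and therefore equals the image of $H^*(F_n(3))$. Dually, the binary operations of $H_*(O)$ and $H_*(F_n)$ satisfy the same relations in arity $3$. By Fact \ref{fact} this defines $\varphi$. It is a coalgebra map because it is one on generators. It preserves the pairing with all monomials in the $\omega_{ab}$, and these span $H^*(F_n(k))$, so it is injective.
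\end{proof}

\begin{Lem}\label{count}
If $\dim H_*(L)\leq 2$ over every field, then $L\simeq S^{n-1}$ for some $n\geq3$. Condition {\rm(d)} holds if and only if $\dim H_*(O(k))\leq k!$ over every field and for every $k$. In that case $\mu$ is bijective, and the isomorphism in {\rm(d)} can be chosen to preserve the coalgebra structures.
\end{Lem}
\begin{proof}
Torsion of order $p$ in $H_*(L;\Z)$ would add at least $2$ to the dimension of the reduced homology mod $p$. So $L$ is a simply connected homology sphere.

Clearly (d) implies the inequalities. Conversely, assume them. By Lemma \ref{indep} they are equalities and $\mu$ is bijective. As the dimension does not depend on the field, $H_*(O(k);\Z)$ is free of rank $k!$. Lemma \ref{three} over $\Q$ shows that the Poisson relations hold integrally, so $\varphi$ is defined over $\Z$. It is injective modulo every prime by the same lemma, hence bijective.
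\end{proof}

\begin{Prop}\label{dual}
Conditions {\rm(a)}, {\rm(b)} and {\rm(d)} are equivalent.
\end{Prop}
\begin{proof}
Condition (b) implies (a) by universal coefficients.

Assume (a). Let $r_k$ be the rank of $H^*(WO(k))\to H^*(\de WO(k))$. By the exact sequence of the pair, (a) says that
\begin{equation}\label{half}
2r_k=\dim H^*(\de WO(k)).
\end{equation}
Put $h=\dim H^*(L)$. The space $\de WO(3)$ consists of three copies of $L\times L$, and $r_3\geq h(2h-1)$ by Lemma \ref{indep}. Thus $2h(2h-1)\leq3h^2$, that is $h\leq2$. This holds over every field, so $L\simeq S^{n-1}$. Then $h=2$ and $r_3=6$, so Lemma \ref{three} applies. By Lemma \ref{count}, to obtain (d) it suffices to show that $\varphi$ is onto.

Let $k\geq3$ and suppose that $\varphi$ is bijective in arities less than $k$. For a set $A$ with $k$ elements let $N(A)\subset H^*(O(A))$ be the kernel of the dual map $\varphi^*$, and put $s=\dim N(A)$. By the inductive hypothesis the classes in $N(A)$ vanish on all faces. We prove that $s=0$ by estimating both sides of \eqref{half} for $S=\{0,\dots,k\}$. Put
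$$t=\binom{k+1}{2}+(k+1).$$

First we bound the right hand side. Since $O(S)$ is a deformation retract of $WO(S)$ disjoint from $\de WO(S)$, we have
$$H_{*-1}(\de WO(S))\cong H_*(WO(S),O(S)\cup\de WO(S)).$$
This is computed by \eqref{ss} with the column $p=0$ deleted. The first page contains, via $\varphi$, the corresponding complex for $F_n$. By Fact \ref{fact} the homology of that subcomplex has dimension at most $2(k+1)!$. The quotient comes from the $t$ trees having a vertex with $k$ inputs, and each of them contributes dimension $2s$. Therefore
$$\dim H^*(\de WO(S))\leq2(k+1)!+2ts .$$

Next we bound the left hand side. For $a\in S$ and $m\in N(S-a)$, let $m_a\in H^*(O(S))$ be the pullback of $m$. It vanishes on the face indexed by $B$ unless $B=\{a,i\}$ or $B=S-a$, because otherwise forgetting $a$ maps this face into a face of $O(S-a)$. On the remaining faces the restrictions are as follows, up to sign and relabelling.
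\begin{itemize}
\item For $B=\{a,i\}$ the class $m_a$ restricts to $m\otimes1$. The class $m_a\omega_{aj}$ restricts to $m\otimes\omega$ if $j=i$, and to $m\omega_{ij}\otimes1$ otherwise.
\item For $B=S-a$ the class $m_a$ restricts to $1\otimes m$, and $m_a\omega_{aj}$ restricts to $\omega\otimes m$.
\end{itemize}
Consider the following $t+1$ families of classes, each parametrized by a vector space $N(S-a)$ of dimension $s$:
$$m_0\,\omega_{01},\qquad m_a\,\omega_{aj}\quad(j<a),\qquad m_a\quad(a\in S).$$
Suppose that a sum of one member of each family vanishes on all faces. The coefficient of $\omega$ on the face $S-0$ shows that the parameter of the first term is zero. The coefficients of $\omega$ on the faces $\{a,j\}$ then show the same for the terms of the second kind. The faces $S-a$ take care of the remaining terms. So the restrictions of these classes to the faces span a space of dimension $(t+1)s$.

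The surjective algebra map $\varphi^*:H^*(O(S))\to H^*(F_n(S))$ factors through restriction to the faces. By the list above it kills each $m_a$, and so it kills all our classes. Hence
$$r_{k+1}\geq(k+1)!+(t+1)s .$$
The two estimates and \eqref{half} give $s=0$. This proves (d).

Finally assume (d), with an isomorphism that preserves coalgebra structures. By Fact \ref{fact}, the integral spectral sequence \eqref{ss} identifies $H_*(WO(k),\de WO(k);\Z)$ with the kernel of $d^1$ in $\bigoplus_TH_*(O(T);\Z)$, the sum over binary trees. This identification is induced by a map of pairs. It is therefore linear over $H^*(WO(k);\Z)=H^*(O(k);\Z)$, which acts on each summand through the composition $O(T)\to O(k)$. So this module depends only on the operad in coalgebras $H_*(O;\Z)$. For $F_n$ it is free on a fundamental class by Fact \ref{fact}, and (b) follows.
\end{proof}

\begin{Prop}\label{coh}
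Conditions {\rm(c)} and {\rm(d)} are equivalent.
\end{Prop}
\begin{proof}
Assume (c). For $S'=\emptyset$ the space $P_{y'}$ is a point. So \eqref{square} says that forgetting the input $i$ has the effect of coning off $\sigma_i$, and it is compatible with the other maps $\sigma_j$. Coning off all the $\sigma_i$ thus gives a weakly contractible space, and
\begin{equation}\label{holes}
(\sigma_i)_{i\in S}:\ \bigoplus_{i\in S}\tH_*(L)\longrightarrow\tH_*(P_y)
\end{equation}
is an isomorphism. By \eqref{proj} and the Leray--Hirsch theorem, $\mu$ is bijective. Lemma \ref{three} gives $\dim H^*(L)\leq2$, so $\dim H^*(O(k))\leq k!$ by induction. Lemma \ref{count} gives (d).

Assume (d). The fibration $\pi$ has a section $y\mapsto u\circ_1y$, so $P_y$ is simply connected. By Lemma \ref{count}, $H^*(O(S+*))$ is free over $H^*(O(S))$ on $1$ and the classes $\omega_{i*}$. By the Eilenberg--Moore theorem these restrict to a basis of $H^*(P_y)$. So \eqref{holes} is an isomorphism over every field, and hence over $\Z$. The homotopy pushout of $P_y\leftarrow L\to P_{y'}$ is simply connected. By Mayer--Vietoris its reduced homology has a basis given by the spheres $\sigma_j$ with $j\in(S-i)\sqcup S'$. This basis maps to a basis of $\tH_*(P_{y\circ_iy'};\Z)$, which proves (c).
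\end{proof}

\medskip

Suppose now that (c) and (d) hold, and choose a weak equivalence $\lambda:S^{n-1}\to L$. The next construction fills in the cospans of To\"en's brane action \cite{Toe}. For $y\in O(S)$, let $D_y$ be obtained from $P_y$ by attaching an $n$-disc $D_i$ along $\sigma_i\lambda$ for each $i\in S$. We have just seen that $D_y$ is weakly contractible.

These spaces form a fibration over $O(S)$. To lift a path, let a point of $D_i$ of radius $\rho\leq1/2$ keep its disc coordinate. Let a point of radius $\rho>1/2$ move radially outwards with constant speed $2\rho-1$. From the moment a point lies in $O(S+*)$, use a lifting function for $\pi$.

\begin{Def}
Let $\hO(S)$ be the space of pairs $(y,g)$, where $y\in O(S)$ and $g:D^n\to D_y$ extends $\sigma_\infty\lambda$. Composition is given by
$$(y,g)\circ_i(y',g')=(y\circ_iy',\,g'_\sharp\, g),$$
where the map $g'_\sharp:D_y\to D_{y\circ_iy'}$ is
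\begin{itemize}
\item $z\mapsto z\circ_iy'$ on $P_y$;
\item the identity on $D_j$ for $j\neq i$;
\item on $D_i$, the map $g'$ followed by the map $D_{y'}\to D_{y\circ_iy'}$ that is $z\mapsto y\circ_iz$ on $P_{y'}$ and the identity on the discs.
\end{itemize}
\end{Def}

The three pieces fit together because \eqref{square} commutes. Associativity, checked on $P_y$ and on each disc, reduces to associativity in $O$. The unit is the characteristic map of the disc in $\Delta=L\cup_\lambda D^n$, which is the space $D_y$ in arity one. The space $\hO(\emptyset)$ is a point. Since the $D_y$ form a fibration with weakly contractible fibres, the projection $\hO\to O$ is an acyclic Serre fibration. Collapsing $P_y$ defines an operad map
$$c:\hO\to\Coend(S^n),\qquad c(y,g):\ D^n/S^{n-1}\xrightarrow{\ g\ }D_y/P_y=\bigvee_SS^n .$$

\begin{Lem}\label{link}
Let $\hat\lambda:S^{n-1}\to\hO(2)$ be a lift of $\lambda$. Up to a reflection of $S^{n-1}$, the map $c\hat\lambda:S^{n-1}\to\Map_*(S^n,S^n\vee S^n)$ is homotopic to the one defined by pairs of little discs.
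\end{Lem}
\begin{proof}
Consider the maps $S^{n-1}\to\Map_*(S^n,S^n\vee S^n)$ whose two projections to $\Map_*(S^n,S^n)$ are homotopic to the constant map at the identity. Up to homotopy they are classified by an integer in
$$\ker\big(\pi_{2n-1}(S^n\vee S^n)\to\pi_{2n-1}(S^n\times S^n)\big)\cong H_{2n}(S^n\times S^n,S^n\vee S^n;\Z).$$
This integer is the degree of the map $(D^n\times D^n,\de)\to(S^n\times S^n,S^n\vee S^n)$ obtained by extending the two projections over $D^n$. For little discs the class is the Whitehead product, so the integer is $\pm1$.

For $c\hat\lambda$ we extend the projections within the weakly contractible space $\hO(1)$. This gives a map
$$(D^n\times D^n,\de)\longrightarrow(\Delta\times\Delta,J),\qquad J=\Delta\times L\cup L\times\Delta .$$
As $\Delta$ is weakly contractible, we must show that $\de(D^n\times D^n)\to J$ is an isomorphism on integral homology in degree $2n-1$.

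Let $E$ be the total space of the family $D_{\lambda(u)}$, for $u\in S^{n-1}$. Let $K$ be the union of $E$ and $D^n\times S^{n-1}$, glued by $(u,x)\mapsto\sigma_\infty\lambda(x)\in D_{\lambda(u)}$. Our map factors as
$$\de(D^n\times D^n)\longrightarrow K\longrightarrow J .$$
The first map is a homology isomorphism, because $S^{n-1}\times D^n\to E$ is a fibrewise weak equivalence. The second is $(u,x)\mapsto(\lambda x,\lambda x)$ on $D^n\times S^{n-1}$. On $E$ its two components forget the inputs $2$ and $1$ respectively.

Let $K'\subset K$ be the complement of the interiors of the discs $D_1$. By coherence, $\sigma_\infty\lambda:S^{n-1}\to P_y\cup D_2$ is a weak equivalence. So $K'$ has the homology of $S^{n-1}$, as does $L\times\Delta$. It therefore suffices to consider $(K,K')\to(J,L\times\Delta)$. By excision this is the map
$$S^{n-1}\times(D^n,S^{n-1})\longrightarrow(D^n,S^{n-1})\times L,\qquad(u,x)\longmapsto(x,\tau\lambda(u)),$$
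which is a homology isomorphism.
\end{proof}

\begin{Prop}\label{loop}
Conditions {\rm(d)} and {\rm(e)} are equivalent.
\end{Prop}
\begin{proof}
We use integral homology. Let $C$ be an operad as in the definition of $\alpha$. The spectrum $\Sigma^\infty CX$ has a natural filtration whose $k$-th quotient is $\Sigma^\infty C(k)_+\wedge_{h\Sigma_k}X^{\wedge k}$ \cite[\S2]{May}. The $k$-th stage is $k$-excisive and agrees with $\Sigma^\infty C$ to order $k$, so it maps by an equivalence to the $k$-th Taylor approximation \cite[\S1]{Goo}. Hence the Taylor tower of $\Sigma^\infty C$ converges on connected spaces, and its $k$-th derivative is $\Sigma^\infty C(k)_+$.

Let $X$ be a wedge of $k$ copies of $S^q$, with fundamental classes $x_1,\dots,x_k$. Call a class in $H_*(CX)$ {\em multilinear} if it is killed by each of the maps collapsing one sphere. These classes form the homology of the $k$-th cross effect. By the filtration, for $j<q-1$ the map $\theta\mapsto\theta(x_1,\dots,x_k)$ identifies $H_j(C(k))$ with the multilinear classes of degree $j+kq$. For $q$ large these classes compute the $j$-th homology group of the derivative, naturally in the functor. By May's theorem, the same statements hold for $\Sigma^\infty\Omega^n\Sigma^n$, with little discs in place of $C$.

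Assume (e). Then $\alpha$ is an isomorphism on multilinear classes, so $H_j(O(k))\cong H_j(F_n(k))$ for all $j$ and $k$. Lemma \ref{count} gives (d).

Assume (d). Let $C$ be the product of $\hO$ with the Barratt--Eccles operad $(E\Sigma_k)_k$, acting through $c$. By Lemma \ref{link}, the binary homology operations of $C$ on $\Omega^n\Sigma^nX$ agree up to sign with those of little discs. These generate $H_*(F_n)$, so $\alpha$ is onto on multilinear classes in the range above. Source and target are free of the same finite rank, so $\alpha$ is bijective there. Thus $\Sigma^\infty\alpha$ is an equivalence on derivatives, and hence on Taylor towers \cite{Goo}. By convergence, $\alpha$ is a homology isomorphism for every connected $X$. Its source and target are then connected $H$-spaces, so it is a weak equivalence.
\end{proof}

Theorem \ref{main} follows from Propositions \ref{dual}, \ref{coh} and \ref{loop}.

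\medskip

From now on $O$ is as in Theorem \ref{geom}, and operad maps are taken in positive arities. Since $O\cong WO$, Lefschetz duality gives (b), and so all the conditions of Theorem \ref{main} hold. By the topological Poincar\'e conjecture, proved by Newman, Freedman and Perelman, we can choose $\lambda:S^{n-1}\to L$ to be a homeomorphism.

\begin{Prop}\label{homeo}
The projection $\hO\to O$ has an operad section $y\mapsto(y,g_y)$ such that each $g_y:D^n\to D_y$ is a homeomorphism.
\end{Prop}
\begin{proof}
Let $|S|\geq2$. By (ii), the boundary of $O(S+*)$ is the union of $\pi^{-1}(\de O(S))$ and the boundaries of the fibres. In particular $\pi$ sends interior points to interior points. The only faces of $O(S+*)$ that do not map into $\de O(S)$ are the $|S|+1$ disjoint copies of $O(S)\times L$ given by the $\sigma_i$ and $\sigma_\infty$. So $\de P_y$ is the disjoint union of the spheres $\sigma_iL$ and $\sigma_\infty L$ when $y$ is interior, and by continuity for all $y$.

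For $|S'|\geq 2$, the map $P_y\cup_LP_{y'}\to P_{y\circ_iy'}$ of compact $n$-manifolds is injective by (i). It is a bijection on boundaries and its target is connected, so it is a homeomorphism by invariance of domain. Hence the pairs $(y,g)$ in which $g$ is a homeomorphism form a suboperad of $\hO$ in positive arities.

Each $D_y$ is a compact contractible manifold bounded by a sphere. By the Poincar\'e conjecture and the generalized Schoenflies theorem it is a disc. Homeomorphisms of $S^{n-1}$ extend continuously to $D^n$ by coning, so our suboperad is a fibre bundle over $O(S)$. Its fibre is the group of homeomorphisms of $D^n$ fixing the boundary, which is contractible by the Alexander trick.

We now build the section by induction on the arity, starting from the unit. By (i), the lower arities determine it on $\de O(S)$. Since the action is free and the fibre is contractible, it extends over the manifold $O(S)/\Sigma_S$.
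\end{proof}

Let $\Emb(S)$ be the space of topological embeddings of $S\times\mathring D^n$ in the open disc $\mathring D^n$, with the compact-open topology. Restricting $g_y^{-1}$ to the interiors of the discs $D_i$ defines an operad map $e:O\to\Emb$. It remains to remove the topological framings carried by these embeddings.

For a monoid $M$ let $M^\bullet$ be the operad with $M^\bullet(S)=M^S$, where $m\circ_im'$ has coordinates $m_j$ for $j\in S-i$ and $m_im'_j$ for $j\in S'$. For $M=\Emb(1)$, restriction to the components gives an operad map $\Emb\to M^\bullet$. The next proof uses the contractibility of the space of finite subsets of a sphere. For little discs, related results on operads without units are in \cite[\S5.4.4]{Lur} and \cite{HKK}.

\begin{Prop}\label{untwist}
Let $M$ be a topological monoid such that $\pi_0M$ is a group. Every operad map $O\to M^\bullet$ is homotopic, through operad maps, to the constant map at the unit.
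\end{Prop}
\begin{proof}
Call a point of $O(S+*)$ {\em linear} if all vertices of its tree lie on the path from $*$ to the root. Every point of $O(S+*)$ determines a partition $\Pi$ of $S$ and a linear point $z\in O(\Pi+*)$, from which it is obtained by inserting a point of $O(B)$ for each block $B\in\Pi$. Let $Q(S)$ be the quotient of $O(S+*)$ that remembers only $(\Pi,z)$. The equivalence relation is a finite union of images of compact spaces $O(\Pi+*)\times\prod_BO(B)^2$, so $Q(S)$ is compact Hausdorff. A surjection $S\to S'$ induces an embedding $Q(S')\subset Q(S)$. Let $R$ be the colimit of the spaces $Q(S)$ over surjections of nonempty sets.

The operation $\circ_*$ makes $U=\{1\}\sqcup R$ a monoid. Taking the coordinate $*$ identifies operad maps $O\to M^\bullet$ with monoid maps $U\to M$, for any monoid $M$. By (i) it follows that $U$ is obtained from the trivial monoid by freely attaching the manifolds $O(k)/\Sigma_{k-1}$ along their boundaries. Each of these boundary inclusions is a retract of an inclusion of polyhedra, so $U$ is a cofibrant monoid. When $\pi_0M$ is a group, homotopy classes of monoid maps $U\to M$ therefore correspond to based homotopy classes of maps between classifying spaces $\mathsf BU\to\mathsf BM$ (see \cite{Vogt}). We show that $\mathsf BU$ is contractible.

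We first claim that
$$p=(p_{i*})_{i\in S}:Q(S)\to L^S$$
is an isomorphism on integral \v Cech cohomology. This is clear for $S=\emptyset$. Consider the map $Q(S+a)\to Q(S)$ that forgets $a$. Since forgetful maps preserve interiors, they change the tree of a point only by deleting a leaf, together with its vertex if that is binary. So the fibre over $(\Pi,z)$ is the image of $P_z\subset O(\Pi+*+a)$. For the same reason, the non-linear points of $P_z$ are exactly those of the spheres $\sigma_iL$ with $i\in\Pi$. Thus the fibre is $P_z$ with each of these spheres collapsed to a point. By coherence, $p_{a*}$ maps it to $L$ by a homotopy equivalence. Comparing Leray spectral sequences over $Q(S)$ shows that $Q(S+a)\to Q(S)\times L$ is a cohomology isomorphism, and the claim follows by induction.

Let $Q'(S)\subset Q(S)$ be the union of the $Q(\Pi)$ over the non-discrete partitions. These subspaces intersect in the same pattern as the diagonals $L^\Pi\subset L^S$. By Mayer--Vietoris, $p$ is a cohomology isomorphism from $(Q(S),Q'(S))$ to $L^S$ relative to its fat diagonal. In both pairs $\Sigma_S$ acts freely off the subspace, so the same holds for the quotient pairs.

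Let $R_k\subset R$ be the image of $Q(k)$. By induction on $k$, the map from $R_k$ to the space of nonempty subsets of $L$ with at most $k$ elements is a cohomology isomorphism. Both are compact ANRs, being obtained by successive attachments of compact ANR pairs, so the map is also an isomorphism on singular homology. The union over $k$ of these spaces of subsets is contractible, because $L$ is connected \cite[3.4.1]{BD}. Hence $R$ is acyclic.

It follows that $U\to\pi_0U$ is a homology isomorphism, where $\pi_0U$ is the multiplicative monoid $\{1,0\}$. The classifying space of this monoid is contractible, so $\mathsf BU$ is acyclic. The group $\pi_1\mathsf BU$ is the group completion of $\pi_0U$, which is trivial. So $\mathsf BU$ is contractible.
\end{proof}

Now take $M=\Emb(1)$. By Kister's theorem \cite{Kis} it is homotopy equivalent to its subgroup of homeomorphisms, so $\pi_0M$ is a group. Let $\Emb^{\fr}(S)$ consist of an element of $\Emb(S)$ together with a path in $M$ from the identity to each of its components. Pointwise composition of paths makes $\Emb^{\fr}$ an operad. By Proposition \ref{untwist}, the map $e$ lifts to an operad map $\tilde e:O\to\Emb^{\fr}$.

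\begin{Prop}\label{equiv}
The operad $\Emb^{\fr}$ is weakly equivalent to $F_n$, and $\tilde e$ is a weak equivalence.
\end{Prop}
\begin{proof}
The inclusion of $\Emb(k)$ in the space of $k$-tuples in $M$ with distinct centres is a weak equivalence, by shrinking the discs in a compact family. Hence the centres give a weak equivalence from $\Emb^{\fr}(k)$ to the configuration space of $k$ points in $\mathring D^n$. Consider the suboperad of $\Emb^{\fr}$ formed by little discs with paths of little discs. It maps by weak equivalences both to $\Emb^{\fr}$ and to the little discs operad, which is weakly equivalent to $F_n$ \cite{Sal0}.

Let $d$ be the degree of $\tilde e\lambda:S^{n-1}\to\Emb^{\fr}(2)\simeq S^{n-1}$. The composite of $\tilde e\lambda$ with the Pontryagin--Thom collapse is a map $c\hat\lambda$ as in Lemma \ref{link}. Its classifying integer is $\pm1$ and is divisible by $d$, so $d=\pm1$. Since $H_*(F_n;\Z)$ is generated in arity $2$, the map $\tilde e$ is onto on integral homology. In arity $k$ both sides are free of rank $k!$, so it is a homology isomorphism. All the spaces are simply connected, so it is a weak equivalence.
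\end{proof}

This completes the proof of Theorem \ref{geom}.

\medskip

\begin{Rem}
If $O(2)$ is contractible and the other hypotheses of Theorem \ref{main} hold, then by \eqref{holes} coherence forces every $P_y$ to be contractible. So $E_\infty$ is the only further coherent operad of this kind.

An operad satisfying the conditions of Theorem \ref{main} shares further properties with $F_n$.
\begin{itemize}
\item The comparison of derivatives in Proposition \ref{loop} gives an equivalence $\Sigma^\infty O(k)_+\simeq\Sigma^\infty F_n(k)_+$ of spectra with $\Sigma_k$-action.
\item The fibrations $\pi$ have sections and fibres $\bigvee_SS^{n-1}$, so $\Omega O(k)\simeq\Omega F_n(k)$.
\item If $4$ does not divide $n$, then (d) and the intrinsic formality theorem of \cite{FW} show that $O$ is rationally equivalent to $F_n$ as an operad.
\end{itemize}
We do not know whether such an operad must be equivalent to $F_n$ integrally. Our proof of Theorem \ref{geom} needs the bundle hypothesis (ii).
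\end{Rem}

\end{document}
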